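\documentclass[12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title{On common intersection patterns in codes\\ and low-rank matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The intersection pattern of two $q$-ary words records how often each pair of symbols occurs in the same coordinate. The Frankl--R\"odl theorem describes the patterns that appear in codes of nearly full rate. In this paper, we study what survives when the rate is small or tends to zero.

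For every fixed $q$, we prove that a code of length $n$ with at least $\exp(n^{1-c})$ words, where $c=c(q)>0$, contains a sequence of polynomial length in which all pairs have exactly the same pattern. The largest codes without such a sequence therefore have stretched exponential size. This decides whether the growth is exponential in the pattern form of the Erd\H{o}s--Szemer\'edi problem on weak $\Delta$-systems, over every alphabet.

More generally, we prove a Ramsey theorem with the same type of bound for any fixed number of integer matrices of rank at most $n$ with entries in $[-n,n]$. Neither symmetry nor positivity is assumed. The proof combines an extremal Gaussian reweighting with a central limit theorem in which the number of summands does not depend on the dimension.
\end{abstract}

\section{Introduction}

The \emph{intersection pattern}, or joint type, of two words $x,y\in[q]^n$ is the $q\times q$ matrix with entries
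\[
M_{ab}(x,y)=|\{i\in[n]:x_i=a,\ y_i=b\}|.
\]
It determines the pair up to a permutation of coordinates. In particular, it determines the Hamming distance, the Lee distance, and every other quantity that is a coordinatewise sum of a fixed function of two symbols.

Frankl and R\"odl \cite[Theorem 1.15]{FR} proved that for every $\eta>0$ there is $\varepsilon>0$ with the following property. If a code contains more than a $(1-\varepsilon)^n$ fraction of the words of some composition, then it realizes every pattern that has the correct marginals and all entries at least $\eta n$. In a code of small rate one cannot prescribe the pattern. One can still ask for many words that pairwise share \emph{some} pattern.

Call distinct words $x_1,\dots,x_r$ a \emph{homogeneous sequence} if the pattern of $(x_i,x_j)$ is the same for all $i<j$. Let $G_q(n,r)$ be the largest size of a code in $[q]^n$ with no homogeneous sequence of length $r$. Ramsey's theorem easily gives sequences whose patterns agree up to a small multiple of $n$, a fact used in generalized Plotkin bounds \cite{WBBJ}. For exact agreement there are at least $n$ colors, and Ramsey's theorem gives nothing below an exponential bound.

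The binary case is classical. Following Erd\H{o}s, Milner and Rado \cite{EMR}, a \emph{weak $\Delta$-system} is a family of sets whose pairwise intersections have equal size. Erd\H{o}s and Szemer\'edi \cite{ES} asked for the growth of $F(n,r)$, the largest size of a family of subsets of $[n]$ with no weak $\Delta$-system of size $r$; see also \cite[Problem 94]{Chung}. Considering sets of one cardinality shows that
\[
F(n,r)\le G_2(n,r)\le (n+1)F(n,r).
\]
Frankl and R\"odl \cite{FR} proved $F(n,r)\le(2-\varepsilon_r)^n$. The base was lowered by Naslund \cite{Nas}, by Kupavskii, Sagdeev and Zakharov \cite{KSZ}, and very recently by Costa and Della Fiore \cite{CD}. In the other direction, Kostochka and R\"odl \cite{KR}, refining a construction of R\"odl and Thoma \cite{RT}, showed that
\begin{equation}\label{eq:KR}
F(n,3)\ge 2^{c(n\log n)^{1/3}}.
\end{equation}

For binary words of equal weight, the pattern is a single inner product. For $q\ge3$ it consists of several bilinear forms, whose linear combinations may be indefinite, asymmetric or nearly degenerate on the code. This leads to two problems:
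\begin{itemize}
\item Decide whether a code of positive rate, over any fixed alphabet, can avoid homogeneous sequences of a fixed length.
\item Find general conditions under which a coloring with polynomially many colors has a subexponential Ramsey bound.
\end{itemize}

\subsection{Our Contributions}

We answer the first question in the negative, with a power saving in the exponent. The only properties of intersection patterns that we use are low rank and bounded integer values, so the proof also addresses the second problem.

\bigskip
\noindent\textbf{Part I: Codes.}

\begin{theorem}[Common intersection patterns]\label{thm:codes}
Let $q\ge2$ and $0<\varepsilon<1/2$, and let $n\ge n_0(q,\varepsilon)$. Every code in $[q]^n$ with at least
\[
\exp\big(n^{1-\varepsilon/(2000q^2)}\big)
\]
words contains a homogeneous sequence of length at least $n^{1/2-\varepsilon}$.
\end{theorem}

\begin{remark}
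The resulting words are equilateral in all $\ell_p$-products of all metrics on the alphabet at once. If the alphabet is an abelian group, then the differences $x_i-x_j$ with $i<j$ all have the same composition.
\end{remark}

\noindent\textbf{Comparison of Bounds.} Fix $q\ge 2$ and $r\ge3$.
\begin{itemize}
\item Since $G_q(n,r)\ge F(n,3)$, Theorem~\ref{thm:codes} and \eqref{eq:KR} give
\[
n^{1/3}\le \log G_q(n,r)\le n^{1-1/(5000q^2)}
\]
for large $n$. Hence $\lim_{n\to\infty}G_q(n,r)^{1/n}=1$. We do not determine the exact power of $n$, and the constants are not optimized.
\item For $q=2$, the bounds of \cite{CD} are $1.760550^n$ when $r=3$ and $1.879130^n$ when $r=4$.
\item A homogeneous sequence is an equidistant code, so its length never exceeds $(q-1)n+1$.
\end{itemize}

\bigskip
\noindent\textbf{Part II: Low-Rank Matrices.}

\begin{theorem}[Ramsey theorem for low-rank colorings]\label{thm:matrices}
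Let $s\ge1$ and $0<\varepsilon<1/2$, and let $n\ge n_0(s,\varepsilon)$. Let $M_1,\dots,M_s$ be $N\times N$ integer matrices of rank at most $n$ with entries in $[-n,n]$. If
\[
N\ge\exp\big(n^{1-\varepsilon/(2000s)}\big),
\]
then there are integers $p_1,\dots,p_s$ and distinct $x_1,\dots,x_r\in[N]$, with $r\ge n^{1/2-\varepsilon}$, such that $M_j(x_u,x_v)=p_j$ for all $j\in[s]$ and all $u<v$.
\end{theorem}

\begin{remark}
Both hypotheses are needed. Coloring pairs in $\{0,1\}^n$ by their first differing coordinate gives bounded entries and no monochromatic triangle. The rank-one matrix $M(x,y)=xy$ has no monochromatic triangle either. Moreover, the case $s=1$ does not imply Theorem~\ref{thm:codes} by merging the matrices into one. Merging $s\ge2$ matrices produces entries of order $n^s$, and the resulting bound exceeds $q^n$.
\end{remark}

Theorem~\ref{thm:matrices} is related to Lovett's theorem \cite{Lov} on large constant rectangles in Boolean matrices of low rank. In our range of entries such rectangles need not exist: every constant rectangle of the inner product matrix of $\{0,1\}^n$ has density at most $2^{-n}$. We find instead a small palette of colors that occurs frequently inside every set that is large for a suitable measure. This measure belongs to the following class.

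\begin{definition}\label{def:regular}
A compactly supported probability measure $\mu$ on $\R^d$, with mean zero and covariance $\Sigma$, is \emph{regular} if $X\sim\mu$ satisfies
\begin{enumerate}
\item[(R1)] $\E e^{\langle v,X\rangle}\le e^{|v|^2/2}$ for all $v\in\R^d$;
\item[(R2)] $\E e^{X^\top EX}\le e^{\tr(E\Sigma)+d\|E\|^2}$ for all symmetric $E$ of operator norm $\|E\|\le1/4$.
\end{enumerate}
\end{definition}

The main analytic ingredient is a central limit theorem for regular measures that is stable under conditioning on rare events. Below, $\W$ is the quadratic Wasserstein distance and $\KL$ is relative entropy.

\begin{theorem}[Stable central limit theorem]\label{thm:clt}
There is an absolute constant $C_0$ with the following property. Let $\mu$ be regular, let $0<\eta\le1/2$, and let $k\ge\eta^{-18}$. If $(X_1,\dots,X_k)$ has an arbitrary joint law $\pi$, then
\[
\W\Big(\frac{X_1+\dots+X_k}{\sqrt k},\ \N(0,\Sigma)\Big)^2\le C_0\Big(\eta^2d+\eta^{-4}\,\KL(\pi\|\mu^{\otimes k})\Big).
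\]
\end{theorem}

Several techniques in the proofs come from earlier work. We use Eldan's stochastic localization \cite{Eld1} in its Gaussian channel form \cite{EM}. Eldan, Mikulincer and Zhai \cite{EMZ} applied it to central limit theorems, and Eldan \cite{Eld2} used it to control covariances at a small cost in entropy. Replacing summands one at a time in Wasserstein distance follows Zhai \cite{Zhai}. Amplifying a bilinear character sum by passing to sums of independent copies is a device from the theory of extractors \cite{Bou,BR}. The last step is the usual neighborhood-chasing proof of Ramsey's theorem.

Section~\ref{sec:pre} collects the background on entropy and the Gaussian channel. Section~\ref{sec:clt} proves Theorem~\ref{thm:clt}, and Section~\ref{sec:forms} applies it to bilinear forms. Section~\ref{sec:main} proves Theorems~\ref{thm:codes} and~\ref{thm:matrices}. Section~\ref{sec:rmk} lists some open problems.

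\section{Preliminaries}\label{sec:pre}

Logarithms are natural, and $C$ denotes an absolute constant that may change from line to line. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_1$ for the operator, Frobenius and trace norms. Inside $\W$ and $\KL$, a random vector stands for its law. Thus $\W(U,V)^2$ is the infimum of $\E|U-V|^2$ over all couplings.

\subsection{Relative entropy}

We use the chain rule, the data processing inequality, and the variational inequality
\begin{equation}\label{eq:gibbs}
\E_\nu f\le\KL(\nu\|\mu)+\log\E_\mu e^f.
\end{equation}
If $X\sim\nu$ and $\nu_Z$ is the conditional law of $X$ given a random variable $Z$, then
\begin{equation}\label{eq:cond}
\E\,\KL(\nu_Z\|\mu)=\KL(\nu\|\mu)+\MI(X;Z),
\end{equation}
where $\MI$ is mutual information.

Condition (R1) implies $\Sigma\preceq I$, and it passes to normalized sums of independent copies. Let $g$ be a standard Gaussian vector. If $X$ satisfies (R1) and $\|T\|<1$, then
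\begin{equation}\label{eq:square}
\E e^{|TX|^2/2}=\E e^{\langle g,TX\rangle}\le\E e^{|T^\top g|^2/2}=\det(I-TT^\top)^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:tilt}
Let $\mu$ be regular and let $D=\KL(\nu\|\mu)$. Then
\begin{enumerate}
\item[(a)] $|\E_\nu X|^2\le2D$;
\item[(b)] $\E_\nu|\Pi X|^2\le2\rank\Pi+4D$ for every orthogonal projection $\Pi$;
\item[(c)] $\|\E_\nu XX^\top-\Sigma\|_1\le2\sqrt{dD}+8D$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:gibbs} and (R1) with $f(x)=\langle\E_\nu X,x\rangle$. For (b), take $f(x)=|\Pi x|^2/4$ and use \eqref{eq:square} with $T=\Pi/\sqrt2$. For (c), condition (R2) and the duality of the operator and trace norms give
\[
t\,\|\E_\nu XX^\top-\Sigma\|_1\le D+dt^2\qquad(0<t\le1/4).
\]
The case $D=0$ is trivial. Otherwise choose $t=\min\{1/4,\sqrt{D/d}\}$.
\end{proof}

\subsection{The Gaussian channel}

Let $X$ be a bounded random vector in $\R^d$, let $(W_t)$ be an independent standard Brownian motion, and put $Y_t=tX+W_t$. Denote by $m_t(y)$ and $\Gamma_t(y)$ the mean and covariance of $X$ given $Y_t=y$. The conditional law has density proportional to $e^{\langle y,x\rangle-t|x|^2/2}$ with respect to the law of $X$. Hence $\Gamma_t$ is the Jacobian of $m_t$. Put $P(t)=\E|m_t(Y_t)|^2$.

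\begin{lemma}[see \cite{GSV,Eld1,EM}]\label{lem:channel}
For $t>0$,
\[
\MI(X;Y_t)=\frac12\int_0^t\big(\E|X|^2-P(v)\big)\,dv,\qquad P'(t)=\E\|\Gamma_t(Y_t)\|_F^2.
\]
Moreover, $Y_t-\int_0^tm_v(Y_v)\,dv$ is a standard Brownian motion.
\end{lemma}

Since $\MI(X;Y_t)+\KL(Y_t\|\N(0,tI))=\frac t2\E|X|^2$, the first identity can be rewritten as
\begin{equation}\label{eq:output}
\KL\big(Y_t\,\|\,\N(0,tI)\big)=\frac12\int_0^tP(v)\,dv.
\end{equation}

We also need two standard facts about the Hermite expansion $f=\sum_{j\ge0}f_j$ of a smooth Lipschitz map of $W\sim\N(0,tI)$:
\begin{equation}\label{eq:hermite}
f_1(W)=(\E\nabla f)\,W,\qquad t\,\E\|\nabla f\|_F^2=\sum_{j\ge1}j\,\E|f_j|^2.
\end{equation}

\section{A central limit theorem for regular measures}\label{sec:clt}

This section proves Theorem~\ref{thm:clt}. Throughout, $\mu$ is regular with covariance $\Sigma$.

\subsection{Linearity of the conditional mean}

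We first show that for small $t$ the conditional mean $m_t$ is close to the linear map $\Sigma$, even when the input law only resembles $\mu$.

\begin{lemma}\label{lem:linear}
Let $X\sim\nu$, where $D=\KL(\nu\|\mu)<\infty$. For $\Lambda\ge4$ put
\[
\beta(t)=\frac{td}{\Lambda}+\Lambda D+\Lambda t^{3/2}d.
\]
Then $R(t):=\E|m_t(Y_t)-\Sigma Y_t|^2\le C\beta(t)$ for $0<t\le1$.
\end{lemma}

\begin{proof}
We will establish the differential inequality
\begin{equation}\label{eq:ode}
tR'(t)\ge\tfrac53R(t)-C\beta(t).
\end{equation}
Fix $t$ and drop it from the notation. Put $u=D+td$ and $u'=D+t^2d$, so that $tu\le u'$, $u/\Lambda\le\beta$ and $\Lambda u'\le\beta$. Let $Y=tX+W$ and $Y'=tX+W'$, where $X,W,W'$ are independent and $W,W'\sim\N(0,tI)$.

\medskip
\noindent\textbf{Step 1: information bounds.} Lemma~\ref{lem:tilt}(b) gives $\E|X|^2\le2d+4D$, so $\MI(X;Y_v)\le v(d+2D)$. By \eqref{eq:cond} and Lemma~\ref{lem:tilt}(a),
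\begin{equation}\label{eq:infoY}
\E\,\KL(\nu_Y\|\mu)\le3u,\qquad P(v)\le10u\quad(0<v\le2t).
\end{equation}
The sum $Y+Y'$ has the law of $Y_{2t}$, and $Y-Y'\sim\N(0,2tI)$ is independent of it. Hence \eqref{eq:output} gives
\[
\MI(Y;Y')\le\KL\big((Y,Y')\,\|\,\N(0,tI)^{\otimes2}\big)=\KL\big(Y_{2t}\,\|\,\N(0,2tI)\big)\le10tu.
\]
Now sample $Z$ from the conditional law of $Y'$ given $Y$, independently of $X$ given $Y$. Then $(Y,Z)$ has the same law as $(Y,Y')$, and $\E[X\mid Y,Z]=m(Y)$. By data processing, $\MI(X;Z)\le\MI(Y;Z)\le10u'$. Therefore
\begin{equation}\label{eq:infoZ}
\E\,\KL(\nu_Z\|\mu)\le11u'.
\end{equation}

\medskip
\noindent\textbf{Step 2: the Hermite expansion.} Put $h=m(Y)-\Sigma Y$, $\Delta(y)=\Gamma(y)-\Sigma$ and $J=\E\|\Delta(Y)\|_F^2$. Given $X$, the vector $h$ is a function of $W$ with Jacobian $\Delta(Y)$. Let $R_j$ be the mean square of its $j$-th Hermite component, averaged over $X$. Then $R=\sum_jR_j$, and \eqref{eq:hermite} gives
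\begin{equation}\label{eq:chaos}
tJ\ge2R-2R_0-R_1.
\end{equation}

We have $\E[h\mid X]=\E[m(Y)\mid X]-t\Sigma X$ and $\E|t\Sigma X|^2\le4u'$. Moreover,
\[
\E\big|\E[m(Y)\mid X]\big|^2=\E\langle m(Y),m(Y')\rangle=\E\langle m(Y),m(Z)\rangle=\E\langle\E[X\mid Z],m(Z)\rangle.
\]
By Lemma~\ref{lem:tilt}(a), \eqref{eq:infoY} and \eqref{eq:infoZ}, the last expression is at most $\sqrt{22u'\cdot10u}\le C(u/\Lambda+\Lambda u')$. Thus $R_0\le C\beta$.

\medskip
\noindent\textbf{Step 3: the first component.} Given $X$, the vector $Y'$ has the law of $Y$ and is independent of $W$. So \eqref{eq:hermite} gives $R_1=\E\langle h,\Delta(Y')W\rangle$.

Let $\Pi(y)$ be the spectral projection of $\Delta(y)$ for the eigenvalues larger than $\Lambda$, and let $\rho(y)$ be its rank. By Lemma~\ref{lem:tilt}(b),
\[
\Lambda\rho(Y)\le\tr\big(\Pi(Y)\Gamma(Y)\big)\le\E\big[|\Pi(Y)X|^2\mid Y\big]\le2\rho(Y)+4\,\KL(\nu_Y\|\mu).
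\]
As $\Lambda\ge4$, this yields $\E\rho\le24u/\Lambda$. Jensen's inequality, Lemma~\ref{lem:tilt}(b) and \eqref{eq:infoZ} now give
\[
\E|\Pi(Y')m(Y)|^2=\E|\Pi(Z)m(Y)|^2\le\E|\Pi(Z)X|^2\le2\,\E\rho+44u'.
\]
Since $W$ is independent of $Y'$, we also have $\E|\Pi(Y')\Sigma Y|^2\le2t^2\E|X|^2+2t\,\E\rho$. Hence
\begin{equation}\label{eq:large}
\E|\Pi(Y')h|^2\le C\beta.
\end{equation}

The other eigenvalues of $\Delta$ lie in $[-1,\Lambda]$. Lemma~\ref{lem:tilt}(c) and \eqref{eq:infoY} give
\[
\E\|\Delta(Y)\|_1\le\E\big\|\E[XX^\top\mid Y]-\Sigma\big\|_1+P(t)\le C(\sqrt{du}+u).
\]
Using $t\sqrt{dD}\le u'$, we obtain
\begin{equation}\label{eq:small}
\E\big|(I-\Pi(Y'))\Delta(Y')W\big|^2\le t\Lambda\,\E\|\Delta(Y)\|_1\le C\beta.
\end{equation}
Split the inner product defining $R_1$ along $\Pi(Y')$, and note that $\E|\Delta(Y')W|^2=tJ$. By \eqref{eq:large}, \eqref{eq:small} and the Cauchy--Schwarz inequality,
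\[
R_1\le\sqrt{C\beta\cdot tJ}+\sqrt{R\cdot C\beta}\le\tfrac18tJ+\tfrac18R+C\beta.
\]
Substituting into \eqref{eq:chaos} gives $tJ\ge\frac53R-C\beta$.

\medskip
\noindent\textbf{Step 4: integration.} With $S=\E XX^\top$, we have
\[
R(t)=P(t)-2t\tr(\Sigma S)+t\tr\Sigma^2+t^2\tr(\Sigma^2S),\qquad \E\Gamma=S-\E mm^\top.
\]
The formula for $P'$ in Lemma~\ref{lem:channel} therefore gives
\[
R'(t)=J-2\,\E\langle m,\Sigma m\rangle+2t\tr(\Sigma^2S)\ge J-20u.
\]
Since $tu\le\beta$, this proves \eqref{eq:ode}. Multiplying by $t^{-8/3}$ and integrating, we get
\[
R(t)\le t^{5/3}R(1)+Ct^{5/3}\int_t^1v^{-8/3}\beta(v)\,dv.
\]
Here $R(1)\le C(d+D)$, and the exponents $0$, $1$, $3/2$ occurring in $\beta$ are smaller than $5/3$. So the right-hand side is at most $C\beta(t)$.
\end{proof}

\begin{corollary}\label{cor:step}
Under the same assumptions, $\W\big(Y_t,\N(0,tI+t^2\Sigma)\big)^2\le Ct^2\beta(t)$.
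\end{corollary}

\begin{proof}
By Lemma~\ref{lem:channel}, $dY_v=m_v(Y_v)\,dv+d\widetilde W_v$ for a Brownian motion $\widetilde W$. Put $A_v=\Sigma(I+v\Sigma)^{-1}$, and solve $d\widehat Y_v=A_v\widehat Y_v\,dv+d\widetilde W_v$ with $\widehat Y_0=0$. Then $\widehat Y_v$ is a centered Gaussian vector. Its covariance solves $K_v'=A_vK_v+K_vA_v+I$, so it equals $vI+v^2\Sigma$. As $\|A_v\|\le1$, Gr\"onwall's inequality gives
\[
|Y_t-\widehat Y_t|\le e\int_0^t|m_v(Y_v)-A_vY_v|\,dv.
\]
We have $\|\Sigma-A_v\|\le v$ and $\E|Y_v|^2\le3vd+4D$. By Lemma~\ref{lem:linear}, the integrand has mean square at most $C\beta(v)\le C\beta(t)$.
\end{proof}

\subsection{Replacing the summands}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
We may assume that $D=\KL(\pi\|\mu^{\otimes k})$ is finite. Let $D_i$ be the relative entropy, with respect to $\mu$, of the law of $X_i$ given $X_1,\dots,X_{i-1}$. Then $\sum_i\E D_i=D$.

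Take $G_1,\dots,G_k\sim\N(0,\Sigma)$ and $g\sim\N(0,I)$, independent of each other and of the $X_i$. Put
\[
H_i=\frac{X_1+\dots+X_i+G_{i+1}+\dots+G_k}{\sqrt k}+\eta g,\qquad t=\frac1{k\eta^2},\qquad\Lambda=\eta^{-4}.
\]
Note that $X_i/\sqrt k+\eta g=(\eta/\sqrt t)(tX_i+\sqrt t\,g)$, and likewise for $G_i$. Applying Corollary~\ref{cor:step} conditionally on $X_1,\dots,X_{i-1}$ gives
\[
\W(H_i,H_{i-1})^2\le\frac Ck\Big(\frac{td}\Lambda+\Lambda\,\E D_i+\Lambda t^{3/2}d\Big).
\]
By the triangle and Cauchy--Schwarz inequalities,
\[
\W(H_k,H_0)^2\le C\Big(\frac d{\eta^2\Lambda}+\Lambda D+\frac{\Lambda d}{\eta^3\sqrt k}\Big)\le C(\eta^2d+\eta^{-4}D).
\]
Removing $\eta g$ from both vectors changes the distance by at most $2\eta\sqrt d$.
\end{proof}

From now on, $U=U_k$ denotes the sum of $k$ independent samples from $\mu$ divided by $\sqrt k$. We write $U',U''$ for independent copies of $U$, and we let $G\sim\N(0,\Sigma)$. Put $C_1=3\sqrt{C_0}$.

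\begin{corollary}\label{cor:sets}
Let $0<\eta\le1/2$ and $k\ge\eta^{-18}$. If a closed set $S\subseteq\R^d$ satisfies $\Pr\big(\dist(G,S)\le C_1\eta\sqrt d\big)\le1/2$, then $\Pr(U\in S)\le e^{-\eta^6d}$.
\end{corollary}

\begin{proof}
Otherwise, conditioning $\mu^{\otimes k}$ on $U\in S$ costs relative entropy at most $\eta^6d$. By Theorem~\ref{thm:clt}, the conditioned sum has squared Wasserstein distance at most $2C_0\eta^2d$ from $G$. But it takes values in $S$, so this squared distance is at least $C_1^2\eta^2d/2$, a contradiction.
\end{proof}

\section{Bilinear forms under regular measures}\label{sec:forms}

In this section, $\mu$ is regular and $\nu$ is any probability measure with $\nu\le e^L\mu$. We estimate the distribution of $X^\top BX'$ for independent $X,X'\sim\nu$. It is essential that $L$ enters the bounds only through the product $L\|B\|$.

\subsection{Upper bounds on the size of a form}

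\begin{lemma}\label{lem:tail}
If $\|B\|\le1/2$, then $\E e^{X^\top BX'}\le\exp\big(8L\|B\|+\|B\|_F^2\big)$.
\end{lemma}

\begin{proof}
Assume $B\ne0$, and put $k=\lfloor1/(2\|B\|)\rfloor$ and $T=kB$. Apply Jensen's inequality once in each variable, and then replace $\nu$ by $\mu$. This gives
\[
\big(\E e^{X^\top BX'}\big)^{k^2}\le\E_{\nu^{\otimes2k}}\prod_{j,l\in[k]}e^{X_j^\top BX_l'}\le e^{2kL}\,\E e^{U^\top TU'}.
\]
By (R1), \eqref{eq:square} and $\|T\|\le1/2$, the last expectation is at most $\det(I-TT^\top)^{-1/2}\le e^{\|T\|_F^2}$. Take $k^2$-th roots and use $k\ge1/(4\|B\|)$.
\end{proof}

For the next two lemmas, assume that $\delta>0$ is smaller than a suitable absolute constant, that $d\ge\delta^{-80}$, and that $\Sigma\succeq\delta I$. Call a nonzero matrix $B$ \emph{flat} if $\|B\|_F^2\ge\delta d\|B\|^2$.

\begin{lemma}\label{lem:norm}
If $B$ is flat and $|x^\top Bx'|\le4d$ for all $x,x'$ in the support of $\mu$, then $\|B\|\le\delta^{-58}$.
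\end{lemma}

\begin{proof}
By the singular value decomposition, there is a coupling of $G_1,G_2\sim\N(0,\Sigma)$ with
\[
\E G_1^\top BG_2=\|\Sigma^{1/2}B\Sigma^{1/2}\|_1\ge\delta\|B\|_1\ge\delta\|B\|_F^2/\|B\|\ge\delta^2d\|B\|.
\]
Apply Theorem~\ref{thm:clt} with $\eta=\delta^3$, $k=\lceil\delta^{-54}\rceil$ and $\pi=\mu^{\otimes k}$. We can extend the coupling by vectors $V_1,V_2$, each distributed as $U$, with $\E|V_j-G_j|^2\le C_0\delta^6d$. All four vectors have mean square at most $d$, so
\[
\E V_1^\top BV_2\ge\big(\delta^2-2\sqrt{C_0}\,\delta^3\big)d\|B\|\ge\tfrac12\delta^2d\|B\|.
\]
On the other hand, $|V_1^\top BV_2|\le4kd$ almost surely. Hence $\|B\|\le8k\delta^{-2}\le\delta^{-58}$.
\end{proof}

\subsection{Decay of the characteristic function}

\begin{lemma}\label{lem:decay}
If $B$ is flat and $\|B\|\le\delta^{235}$, then
\[
\big|\E e^{iX^\top BX'}\big|\le\exp\big(4L\|B\|-\delta^{79}\|B\|_F^2\big).
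\]
\end{lemma}

\begin{proof}
Denote the left-hand side by $\gamma$. Put $k=\lfloor1/\|B\|\rfloor$ and $T=kB$. Then $k\ge\delta^{-234}$, $\|T\|\le1$ and $\|T\|_F^2\ge\delta d/4$.

\medskip
\noindent\textbf{Step 1: amplification.} By Jensen's inequality, there is a function $\psi$ of modulus one such that
\[
\gamma^k\le\E_{X'}\big|\E_Xe^{iX^\top BX'}\big|^k=\E_{X_1,\dots,X_k}\E_{X'}\,\psi(X')\,e^{i(X_1+\dots+X_k)^\top BX'}.
\]
Raise this to the $k$-th power and apply Jensen's inequality to the outer expectation. Expand the inner power using $k$ copies of $X'$, and replace $\nu$ by $\mu$ in all $2k$ variables. The phases and the normalized densities of the copies of $X'$ can be averaged conditionally on their sum. Also, \eqref{eq:square} gives $\Pr(|U'|>3\sqrt d)\le e^{-d}$. We conclude that
\begin{equation}\label{eq:amp}
\gamma^{k^2}\le e^{2kL}\big(e^{-d}+\E|\varphi(U)|\big),\qquad\varphi(u)=\E\,H(U')\,e^{iu^\top TU'},
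\end{equation}
where $|H|\le1$ and $H$ vanishes outside the ball of radius $3\sqrt d$.

\medskip
\noindent\textbf{Step 2: a small ball estimate.} Put $A=\Sigma^{1/2}T$, so that $\|A\|\le1$ and $\tr(A\Sigma A^\top)\ge\delta^3d/4$. For every $w\in\R^d$,
\[
\E e^{-|A(G-w)|^2/2}\le\det(I+A\Sigma A^\top)^{-1/2}\le e^{-\delta^3d/16}.
\]
By Markov's inequality, $|A(G-w)|\le(C_1+1)\delta^2\sqrt d$ has probability at most $1/2$. Corollary~\ref{cor:sets} with $\eta=\delta^2$ then gives $\Pr\big(|A(U'-w)|\le\delta^2\sqrt d\big)\le e^{-\delta^{12}d}$. Taking $w=U''$, we obtain
\[
\kappa:=\E e^{-|A(U'-U'')|^2/2}\le2e^{-\delta^{12}d}.
\]

\medskip
\noindent\textbf{Step 3: $\varphi$ is small near a Gaussian point.} Expand
\[
\varphi(G+z)=\sum_{j\ge0}\frac{i^j}{j!}\langle z^{\otimes j},\Phi_j(G)\rangle,\qquad\Phi_j(u)=\E\,H(U')\,e^{iu^\top TU'}(TU')^{\otimes j}.
\]
Integrating over $G$ first gives
\[
\E|\Phi_j(G)|^2=\E\,H(U')\overline{H(U'')}\,\langle TU',TU''\rangle^j\,e^{-|A(U'-U'')|^2/2}\le(9d)^j\kappa.
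\]
Consequently, for $\rho=C_1\delta^{13}\sqrt d$,
\[
\E\sup_{|z|\le\rho}|\varphi(G+z)|\le e^{3\rho\sqrt d}\sqrt\kappa\le\tfrac12e^{-\delta^{12}d/4}.
\]
So the closed set $S=\{u:|\varphi(u)|\ge e^{-\delta^{12}d/4}\}$ satisfies the hypothesis of Corollary~\ref{cor:sets} with $\eta=\delta^{13}$. It follows that $\Pr(U\in S)\le e^{-\delta^{78}d}$.

Since $|\varphi|\le1$, inequality \eqref{eq:amp} now gives $\gamma^{k^2}\le3e^{2kL-\delta^{78}d}\le e^{2kL-\delta^{79}d}$. Finally, $1/k\le2\|B\|$ and $d/k^2\ge d\|B\|^2\ge\|B\|_F^2$.
\end{proof}

\section{Homogeneous sequences in low-rank matrices}\label{sec:main}

We now prove Theorems~\ref{thm:codes} and~\ref{thm:matrices}. Let $M_1,\dots,M_s$ be as in Theorem~\ref{thm:matrices}, and put
\[
d=2sn,\qquad a=n^{-\varepsilon/(1000s)},\qquad b=\frac{ad}s,\qquad\delta=a^2,\qquad L=\delta^{80}\sqrt d.
\]
The assumption on $N$ reads $N\ge e^{n\sqrt a}$. All estimates below hold for $n\ge n_0(s,\varepsilon)$.

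In each $M_j$, choose a nonsingular submatrix of order $\rank M_j$ whose determinant has the largest absolute value. By Cramer's rule, every column of $M_j$ is a combination of the chosen columns with coefficients in $[-1,1]$. Thus $M_j(x,y)=\langle u_{j,x},v_{j,y}\rangle$ with $u_{j,x}\in[-n,n]^n$ and $v_{j,y}\in[-1,1]^n$. Concatenating the $2s$ vectors attached to $x$ gives $z_x\in\R^d$ with $|z_x|\le n^2$ and
\[
M_j(x,y)=z_x^\top B_jz_y,\qquad\|B_j\|=1,\qquad\|B_j\|_F^2=n.
\]

We smooth these vectors slightly. Let $\lambda$ be the uniform probability measure on
\[
\Omega=[N]\times[-n^{-4},n^{-4}]^d.
\]
For $\omega=(x,\zeta)$, call $x$ the \emph{index} of $\omega$, and put $z(\omega)=z_x+\zeta$. Under $\lambda$, the vector $z$ has norm at most $2n^2$ and density at most $n^{4d}$. The \emph{color} of a pair $(\omega,\omega')$ with indices $x,x'$ is $(M_j(x,x'))_{j\in[s]}\in\Z^s$. We have
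\begin{equation}\label{eq:smooth}
|z(\omega)^\top B_jz(\omega')-M_j(x,x')|\le1.
\end{equation}

\subsection{An extremal Gaussian weight}

For a positive definite matrix $Q$, let $V(Q)$ be the Gram matrix of the $s$ matrices $Q^{1/2}B_jQ^{1/2}$ in the Frobenius inner product. For $m\in\R^d$, define
\begin{align*}
Z(Q,m)&=\int_\Omega\exp\big(-\tfrac12(z-m)^\top Q^{-1}(z-m)\big)\,d\lambda,\\
\Psi(Q,m)&=\log Z(Q,m)-\frac a2\log\det Q-\frac b2\log\det\big(I+V(Q)\big).
\end{align*}
Let $q_1,\dots,q_d$ be the eigenvalues of $Q$. Since $z$ has bounded density and bounded support, $Z(Q,m)$ is at most a constant, depending on $\lambda$, times $\prod_l\min\{1,\sqrt{q_l}\}$. As $0<a<1$, it follows that $\Psi\to-\infty$ uniformly in $m$ when some $q_l$ tends to $0$ or $\infty$. Also $\Psi\to-\infty$ when $|m|\to\infty$ with $Q$ in a compact set. Hence $\Psi$ attains its maximum.

Fix a maximizer $(Q,m)$. Define a vector $X$ and a probability measure $\widetilde\mu$ on $\Omega$ by
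\[
X=Q^{-1/2}(z-m),\qquad d\widetilde\mu=\frac{e^{-|X|^2/2}}{Z(Q,m)}\,d\lambda,
\]
and let $\mu$ be the law of $X$ under $\widetilde\mu$. Choose an orthogonal $s\times s$ matrix $O$ such that $OV(Q)O^\top$ is diagonal. The matrices
\[
A_j=\sum_{l\in[s]}O_{jl}\,Q^{1/2}B_lQ^{1/2}
\]
are then pairwise orthogonal. Put $\sigma_j=\|A_j\|_F$.

\begin{lemma}\label{lem:weight}
The measure $\mu$ is regular, $\Sigma\succeq aI$, and $\|A_j\|^2\le(1+\sigma_j^2)/b$ for all $j\in[s]$. Moreover, each index has $\widetilde\mu$-probability at most $e^{-n\sqrt a/2}$.
\end{lemma}

\begin{proof}
Replacing $m$ by $m+Q^{1/2}v$ multiplies $Z$ by $\E_\mu e^{\langle v,X\rangle-|v|^2/2}$. Maximality therefore gives (R1). In particular, $\mu$ has mean zero and $\Sigma\preceq I$.

Next, let $E$ be symmetric with $\|E\|\le1/4$, and put $R=(I-2E)^{-1}$. Replacing $Q$ by $Q^{1/2}RQ^{1/2}$ multiplies $Z$ by $\E_\mu e^{X^\top EX}$. By maximality and the concavity of $\log\det$,
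\[
\log\E_\mu e^{X^\top EX}\le\frac a2\log\det R+\frac b2\sum_{j\in[s]}\frac{\tr(RA_jRA_j^\top)-\sigma_j^2}{1+\sigma_j^2}.
\]
We have $\log\det R\le2\tr E+4d\|E\|^2$. From $\|R-I\|\le4\|E\|$ and $\|R-I-2E\|\le8\|E\|^2$ we also get
\[
\tr(RA_jRA_j^\top)-\sigma_j^2\le2\tr\big(E(A_jA_j^\top+A_j^\top A_j)\big)+32\|E\|^2\sigma_j^2.
\]
Therefore
\[
\log\E_\mu e^{X^\top EX}\le\tr(E\Sigma_0)+18ad\|E\|^2,\qquad\Sigma_0=aI+b\sum_{j\in[s]}\frac{A_jA_j^\top+A_j^\top A_j}{1+\sigma_j^2}.
\]
The left-hand side is at least $\tr(E\Sigma)$. Letting $E\to0$ in every direction shows that $\Sigma=\Sigma_0$. This proves (R2) and $\Sigma\succeq aI$. The bound on $\|A_j\|$ follows from $\Sigma_0\preceq I$.

It remains to bound $Z=Z(Q,m)$ from below. On the one hand,
\[
\Psi(Q,m)\ge\Psi(n^4I,0)\ge-2-2ad\log n-5bs\log n\ge-8ad\log n.
\]
On the other hand, the density bound gives $Z\le n^{5d}(\det Q)^{1/2}$, and so
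\[
\Psi(Q,m)\le(1-a)\log Z+5ad\log n.
\]
Hence $Z\ge n^{-14ad}$. Each index thus has probability at most $n^{14ad}/N\le e^{-n\sqrt a/2}$.
\end{proof}

\subsection{A small palette}

\begin{lemma}\label{lem:palette}
There are a set $\Omega_0\subseteq\Omega$ with $\widetilde\mu(\Omega_0)\ge n^{-3s}$ and a palette $\mathcal P\subseteq\Z^s$ with $|\mathcal P|\le\delta^{-340s}$ such that the following holds. If $S\subseteq\Omega_0$ and $\widetilde\mu(S)\ge e^{-L}$, then two independent samples from $\widetilde\mu(\cdot\mid S)$ have distinct indices and a color in $\mathcal P$ with probability at least $n^{-s}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the set $\Omega_0$.} Put $F_j(\omega,\omega')=\sum_lO_{jl}\,z(\omega)^\top B_lz(\omega')$. By \eqref{eq:smooth}, $|F_j|\le\sqrt s\,(n+1)\le d$. Writing $X=X(\omega)$ and $X'=X(\omega')$ and expanding around $m$ gives
\[
F_j(\omega,\omega')=c_j+g_j(\omega)+g_j'(\omega')+X^\top A_jX'.
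\]
Since $m=\E_{\widetilde\mu}z$, each of $c_j$, $c_j+g_j$ and $c_j+g'_j$ is an average of values of $F_j$. Hence $|g_j|,|g'_j|\le2d$ and $|X^\top A_jX'|\le4d$.

By the pigeonhole principle, there is a set $\Omega_0$ of measure at least $(4d+1)^{-2s}\ge n^{-3s}$ on which every $g_j$ and $g_j'$ varies by at most $1$. So there are constants $c'_j$ such that the color $p$ of any pair in $\Omega_0\times\Omega_0$ satisfies
\begin{equation}\label{eq:color}
\big|(Op)_j-c'_j-X^\top A_jX'\big|\le\sqrt s+2\qquad(j\in[s]).
\end{equation}

\medskip
\noindent\textbf{Step 2: tails and Fourier coefficients.} Put $\bar\sigma_j=\max\{1,\sigma_j\}$ and $\mathcal J=\{j:\sigma_j>1\}$. Lemma~\ref{lem:weight} gives $\|A_j/\bar\sigma_j\|\le\sqrt{2/b}\le1/\sqrt{s\delta d}$. For nonzero $\tau\in\R^{\mathcal J}$, the matrix $A(\tau)=\sum_{j\in\mathcal J}\tau_jA_j/\sigma_j$ therefore satisfies
\[
\|A(\tau)\|_F=|\tau|,\qquad\|A(\tau)\|\le|\tau|/\sqrt{\delta d}.
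\]
Thus $A(\tau)$ is flat. In particular, Lemma~\ref{lem:norm} applies to $A_j$ for $j\in\mathcal J$ and gives $\sigma_j\le\delta^{-58}\sqrt d$.

Fix $S$ as in the statement, and sample $\omega,\omega'$ independently from $\widetilde\mu(\cdot\mid S)$. The law $\nu$ of $X$ satisfies $\nu\le e^L\mu$. Put $\xi_j=X^\top A_jX'/\bar\sigma_j$. Lemma~\ref{lem:tail} gives $\E e^{\pm\xi_j}\le e^2$, so
\begin{equation}\label{eq:tails}
\Pr\big(\max_j|\xi_j|>1/\delta\big)\le2se^{2-1/\delta}.
\end{equation}
For $\delta^{-40}\le|\tau|\le\delta^{236}\sqrt d$, Lemma~\ref{lem:decay} gives
\begin{equation}\label{eq:fourier}
\Big|\E\exp\Big(i\sum_{j\in\mathcal J}\tau_j\xi_j\Big)\Big|\le\exp\big(\delta^{79}(4|\tau|-|\tau|^2)\big)\le e^{-1/(2\delta)}.
\end{equation}

\medskip
\noindent\textbf{Step 3: hitting a grid.} Let $h=\delta^{40}$, $K=\lfloor\delta^{280}\sqrt d\rfloor$ and $\ell=\lceil1/\delta\rceil$. Consider the following power of the Fej\'er kernel:
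\[
f(v)=\Big(\frac{\sin\pi Kv}{K\sin\pi v}\Big)^{2\ell}.
\]
It is a $1$-periodic trigonometric polynomial of degree less than $\ell K$, with nonnegative coefficients that sum to $1$. As $f\ge0$, its constant coefficient is the largest one, and so is at least $1/(2\ell K)\ge4/n$. Moreover, $f\le1$ everywhere, and $f(v)\le4^{-\ell}$ when $\dist(v,\Z)\ge1/K$.

Every nonzero frequency $\tau$ of $\prod_{j\in\mathcal J}f(\xi_j/h)$ satisfies $2\pi/h\le|\tau|\le2\pi\sqrt s\,\ell K/h$, so \eqref{eq:fourier} applies to it. Therefore
\[
\E\prod_{j\in\mathcal J}f(\xi_j/h)\ge4n^{-s}-e^{-1/(2\delta)}.
\]
Since $1/\delta$ is a positive power of $n$, the quantities $e^{-1/(2\delta)}$ and $4^{-\ell}$ and the bound in \eqref{eq:tails} are all $o(n^{-s})$. Hence, with probability at least $2n^{-s}$,
\begin{equation}\label{eq:event}
|\xi_j|\le1/\delta\quad(j\in[s]),\qquad\dist(\xi_j,h\Z)<h/K\quad(j\in\mathcal J).
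\end{equation}

\medskip
\noindent\textbf{Step 4: counting colors.} Let $\mathcal P$ be the set of colors of all pairs in $\Omega_0\times\Omega_0$ that satisfy \eqref{eq:event}. This set does not depend on $S$.

For $j\in\mathcal J$, condition \eqref{eq:event} confines $X^\top A_jX'$ to at most $2\delta^{-41}+3$ intervals of length $2\sigma_jh/K\le4\delta^{-298}$. For $j\notin\mathcal J$, it confines $X^\top A_jX'$ to one interval of length $2/\delta$. The unit cubes centered at the points of $\mathcal P$ have disjoint interiors. Rotating them by $O$ and comparing volumes using \eqref{eq:color}, we get
\[
|\mathcal P|\le\big((2\delta^{-41}+3)(4\delta^{-298}+4\sqrt s+4)\big)^s\le\delta^{-340s}.
\]
Finally, by Lemma~\ref{lem:weight}, the two samples have the same index with probability at most $e^{L-n\sqrt a/2}\le n^{-s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
Take $\Omega_0$ and $\mathcal P$ from Lemma~\ref{lem:palette}. Then $|\mathcal P|\le n^{0.68\varepsilon}$, while $L\ge n^{1/2-0.16\varepsilon}$. With $r=\lceil n^{1/2-\varepsilon}\rceil$, it follows that
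\begin{equation}\label{eq:budget}
(3+2r|\mathcal P|)\,s\log n\le L.
\end{equation}

We construct sets $\Omega_0=S_0\supseteq S_1\supseteq\dots\supseteq S_{r|\mathcal P|}$ with $\widetilde\mu(S_t)\ge n^{-(3+2t)s}$. Given $S_{t-1}$, inequality \eqref{eq:budget} allows us to apply Lemma~\ref{lem:palette} to it. By averaging, there are $\omega_t\in S_{t-1}$ and $p^{(t)}\in\mathcal P$ such that the set
\[
S_t=\{\omega'\in S_{t-1}:\ (\omega_t,\omega')\text{ has distinct indices and color }p^{(t)}\}
\]
has relative measure at least $n^{-s}/|\mathcal P|\ge n^{-2s}$ in $S_{t-1}$.

The points $\omega_t$ have distinct indices, and $(\omega_t,\omega_{t'})$ has color $p^{(t)}$ whenever $t<t'$. Some color occurs at least $r$ times among the $p^{(t)}$. The indices of the corresponding points, taken in order, form the required sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
Index the rows and columns by the codewords. For each pair of symbols, the corresponding entry of the intersection pattern of $(x,y)$ is the inner product of a vector in $\{0,1\}^n$ depending on $x$ with one depending on $y$. This gives $q^2$ integer matrices of rank at most $n$ with entries in $[0,n]$. Apply Theorem~\ref{thm:matrices} with $s=q^2$.
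\end{proof}

\section{Concluding remarks}\label{sec:rmk}

We have shown that codes of stretched exponential size contain long homogeneous sequences, and that this follows from low rank and bounded integer entries alone. Three questions remain.

\paragraph{The exact exponent.} Our upper bound on $\log G_q(n,r)$ has an exponent that tends to $1$ as $q$ grows, while \eqref{eq:KR} gives the exponent $1/3$ for all $q$.

\begin{question}
Is $\log G_q(n,r)=n^{1/3+o(1)}$ for all fixed $q\ge2$ and $r\ge3$? Can the exponent at least be bounded away from $1$ independently of $q$?
\end{question}

\paragraph{Larger entries.} Lemma~\ref{lem:decay} controls only low frequencies. This is why we need the entries to be not much larger than the rank.

\begin{question}
Does Theorem~\ref{thm:matrices} hold for entries bounded by an arbitrary fixed power of $n$, with a saving in the exponent that depends on this power?
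\end{question}

\paragraph{Patterns of more than two words.} The pattern of $t$ words counts the occurrences of each element of $[q]^t$ among the coordinates. Theorem~\ref{thm:codes} proves the case $t=2$ of the following statement.

\begin{conjecture}
Fix $q$, $t$, $r$ and $\varepsilon>0$. For large $n$, every code in $[q]^n$ with at least $(1+\varepsilon)^n$ words contains a sequence of $r$ distinct words whose subsequences of length $t$ all have the same pattern.
\end{conjecture}

\begin{thebibliography}{99}
\bibitem{BR} E. Ben-Sasson and N. Ron-Zewi, From affine to two-source extractors via approximate duality, \emph{SIAM J. Comput.} 44 (2015).
\bibitem{Bou} J. Bourgain, More on the sum-product phenomenon in prime fields and its applications, \emph{Int. J. Number Theory} 1 (2005).
\bibitem{Chung} F. R. K. Chung, Open problems of Paul Erd\H{o}s in graph theory, \emph{J. Graph Theory} 25 (1997).
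\bibitem{CD} S. Costa and S. Della Fiore, Sunflowers and friends: new bounds via quasi-additivity, arXiv:2612.41326.
\bibitem{EM} A. El Alaoui and A. Montanari, An information-theoretic view of stochastic localization, \emph{IEEE Trans. Inform. Theory} 68 (2022).
\bibitem{Eld1} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{Eld2} R. Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation, \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{EMZ} R. Eldan, D. Mikulincer and A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding, \emph{Ann. Probab.} 48 (2020).
\bibitem{EMR} P. Erd\H{o}s, E. C. Milner and R. Rado, Intersection theorems for systems of sets (III), \emph{J. Austral. Math. Soc.} 18 (1974).
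\bibitem{ES} P. Erd\H{o}s and E. Szemer\'edi, Combinatorial properties of systems of sets, \emph{J. Combin. Theory Ser. A} 24 (1978).
\bibitem{FR} P. Frankl and V. R\"odl, Forbidden intersections, \emph{Trans. Amer. Math. Soc.} 300 (1987).
\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, Mutual information and minimum mean-square error in Gaussian channels, \emph{IEEE Trans. Inform. Theory} 51 (2005).
\bibitem{KR} A. V. Kostochka and V. R\"odl, On large systems of sets with no large weak $\Delta$-subsystems, \emph{Combinatorica} 18 (1998).
\bibitem{KSZ} A. Kupavskii, A. Sagdeev and D. Zakharov, Cutting corners, arXiv:2211.17150.
\bibitem{Lov} S. Lovett, Communication is bounded by root of rank, \emph{J. ACM} 63 (2016).
\bibitem{Nas} E. Naslund, Upper bounds for families without weak Delta-systems, arXiv:2203.13370.
\bibitem{RT} V. R\"odl and L. Thoma, On the size of set systems on $[n]$ not containing weak $(r,\Delta)$-systems, \emph{J. Combin. Theory Ser. A} 80 (1997).
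\bibitem{WBBJ} X. Wang, A. J. Budkuley, A. Bogdanov and S. Jaggi, When are large codes possible for AVCs?, \emph{Proc. IEEE Int. Symp. Inform. Theory} (2019).
\bibitem{Zhai} A. Zhai, A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate, \emph{Probab. Theory Related Fields} 170 (2018).
\end{thebibliography}

\end{document}
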